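\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\def\real{{\mathbb R}}
\def\complex{{\mathbb C}}
\def\torus{{\mathbb T}}
\def\zed{{\mathbb Z}}
\def\eps{\varepsilon}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[Smooth KAM tori are never isolated]
{Lagrangian KAM tori of smooth symplectic maps are never isolated}
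\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Lagrangian, or more generally coisotropic, Diophantine invariant torus of a $C^\infty$ symplectic map is accumulated by other such tori. No non-degeneracy, analyticity or exactness is assumed. More precisely, either every neighborhood of the torus contains a positive measure set of KAM tori with twist, or the torus belongs to a smooth one-parameter family of tori with the same frequency. This extends Herman's last geometric theorem to all dimensions, and shows that the isolated smooth KAM torus asked for by Eliasson, Fayad and Krikorian does not exist. The one-parameter family may be all there is. The arithmetic hypothesis is also optimal: every Liouville vector is the frequency of an isolated torus of a smooth Hamiltonian. For a dense set of frequencies the Hamiltonian can be taken real analytic. This answers a question of Farr\'e and Fayad.
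\end{abstract}

\maketitle

\section{Introduction}

Quasi-periodic invariant tori are the main known source of stability in conservative dynamics. Let $f$ be a $C^\infty$ symplectic diffeomorphism between open subsets of a symplectic manifold $(\cM,\Omega)$. Write $\torus^n=\real^n/\zed^n$ and $T_\omega(\theta)=\theta+\omega$. By a \emph{KAM torus} we mean a $C^\infty$ embedding $K:\torus^n\to\cM$, or its image, such that
\[ f\circ K=K\circ T_\omega \]
for a Diophantine vector $\omega$, called its frequency. The torus is \emph{coisotropic} if each of its tangent spaces contains its own $\Omega$-orthogonal. When $\Omega$ is exact, this happens precisely when $\dim\cM=2n$, and the torus is then Lagrangian.

The theorems that produce such tori rely on a twist condition or on a supply of external parameters. This is the case for the a posteriori theorem of \cite{dgjv05} and for its presymplectic extension by Alishah and de la Llave \cite{al12}. In those papers twist also implies that the torus with a given frequency is locally unique. Here we ask what remains when we are given a single map with one KAM torus, and nothing else is assumed. In rough terms, the answer is the following.

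\begin{theorem}\label{rough}
A coisotropic KAM torus of positive codimension of a $C^\infty$ symplectic map is never isolated. Either each of its neighborhoods contains a positive measure set of KAM tori, or it belongs to a smooth one-parameter family of KAM tori with the same frequency.
\end{theorem}

Thus local uniqueness, which is usually deduced from twist, is by itself enough to give a positive measure of tori. Section~\ref{sec:results} contains the precise statement, the version for flows, and two theorems showing that it is optimal.

For invariant circles of area preserving maps, both alternatives give positive measure, and one recovers Herman's last geometric theorem for such circles \cite{fk09}. In higher dimension, Herman conjectured that positive measure always holds for analytic systems, and announced that it can fail for smooth ones \cite{he98}. Eliasson, Fayad and Krikorian \cite{efk15} proved the alternative of Theorem~\ref{rough} for Lagrangian tori of \emph{analytic} Hamiltonians. They use the Birkhoff normal form: if it satisfies R\"ussmann's condition there is positive measure, and otherwise analyticity turns its degeneracy into a family of tori. They also constructed smooth Hamiltonians for which positive measure fails (see also \cite{fs17}), and asked for a smooth example with an isolated KAM torus, which would show that their theorem is a purely analytic phenomenon. By Theorem~\ref{rough} there is no such example.

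For Liouville frequencies, Bounemoura \cite{bo16} proved that twist still gives positive measure. Farr\'e and Fayad \cite{ff19} constructed analytic examples without positive measure, in which the torus lies in a hypersurface of invariant tori. They pointed out that the existence of an isolated Liouville torus was open, even for smooth Hamiltonians. We construct smooth examples for every Liouville frequency, and analytic ones for a dense set of frequencies. Hence, \emph{a non-resonant vector is the frequency of an isolated Lagrangian torus of a smooth Hamiltonian if and only if it is not Diophantine}.

The proof of Theorem~\ref{rough} makes no use of normal forms. We first reduce the problem to the study of one function $b$ of the actions: there is a KAM torus wherever $\nabla b$ takes its value in a certain Cantor set. The reduction combines known ideas, namely Moser's modifying terms \cite{mo67}, the automatic reducibility of \cite{dgjv05,al12}, and Whitney smoothness in the frequency \cite{po82}. For a fixed frequency, a potential of this kind was introduced in \cite{ghl14}. The difficulty is that $b$ may be flat, so the image of $\nabla b$ might run through the gaps of the Cantor set without meeting it. A general smooth map can do this. The new ingredient, Proposition~\ref{ruling}, shows that a \emph{gradient} can do it only if it is constant on a segment through the origin. It is a quantitative version of the classical fact that graphs with identically degenerate Hessian are ruled \cite{hn59}.

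\begin{remark}
We do not assume that $\Omega$ is exact, a hypothesis whose removal is raised in \cite{al12}. The restriction of $\Omega$ to the torus is then a presymplectic form, and its kernel may be an irrational foliation. Under non-degeneracy assumptions, coisotropic KAM tori were first studied by Parasyuk \cite{pa84} and Herman \cite{he91}.
\end{remark}

\subsection{Examples and comments}
Consider the integrable maps $(\theta,r)\mapsto(\theta+\nabla\beta(r),r)$. For $\beta=\omega\cdot r$, only the second alternative of Theorem~\ref{main} below holds at $r=0$. For $\beta=\omega\cdot r+e^{-1/|r|^2}$, only the first one holds. The two maps have the same Taylor series along $r=0$, so no formal invariant decides between the alternatives.

Coisotropy cannot be dropped: Sevryuk \cite{se21} has analytic examples of isolated Diophantine tori that are not coisotropic. The analogous statement for elliptic equilibria of smooth Hamiltonians is also false \cite{fs17}. Herman's conjecture for analytic systems is not addressed here; a proof for elliptic equilibria is proposed in \cite{gs19}.

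\section{Preliminaries and motivation}\label{sec:prelim}

We write $|\cdot|$ for Euclidean and operator norms, and $\avg$ for the average over $\torus^n$. For $\gamma,\tau>0$, the set $DC(\gamma,\tau)$ consists of those $\omega\in\real^n$ for which
\begin{equation}\label{dioph}
|k\cdot\omega-l|\ge\gamma|k|^{-\tau}\qquad\forall k\in\zed^n\setminus\{0\},\ l\in\zed .
\end{equation}
A vector is Diophantine if it belongs to one of these sets. For flows, one imposes \eqref{dioph} only with $l=0$. The frequency of a flow is \emph{non-resonant} if $k\cdot\omega\neq0$ for all $k\in\zed^n\setminus\{0\}$, and \emph{Liouville} if it is non-resonant and not Diophantine.

\subsection{The geometry of coisotropic tori}
Let $K_0:\torus^n\to\cM$ be a coisotropic KAM torus of codimension $d\ge1$, with frequency $\omega\in DC(\gamma,\tau)$. The form $\Omega_0=K_0^*\Omega$ is invariant under the minimal translation $T_\omega$, so it has constant coefficients. Its kernel has dimension $d$. Let $w_1,\dots,w_d$ be a basis of the kernel, let $W$ be the $n\times d$ matrix with these columns, and choose linear forms $x_i$ on $\real^n$ with $x_i(w_j)=\delta_{ij}$.

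Two coisotropic embeddings of the same presymplectic manifold have symplectomorphic neighborhoods, by a map that identifies the embeddings \cite{go82}. We may therefore assume that
\begin{gather*}
\cM=\torus^n\times\real^d,\qquad \Omega=\Omega_0+\sum_{i=1}^d dx_i\wedge dr_i,\\
K_0(\theta)=(\theta,0),\qquad f(\theta,0)=(\theta+\omega,0),
\end{gather*}
with $f$ defined for $r$ in a ball around $0$. We lift maps to $\real^{n+d}$, identify $\real^n$ with $\real^n\times\{0\}$, and write $\Omega(\xi,\eta)=\xi^\intercal J\eta$ with a constant matrix $J$. The $\Omega$-orthogonal of $\real^n$ is $W\real^d$, and $\Omega(w_i,\xi)$ is the $r_i$-component of $\xi$. In the Lagrangian case $n=d$, $\Omega_0=0$ and $W=I$.

We consider embeddings $K=K_0+U$ with $U$ periodic. For $a\in\real^n$, put
\[ A_a(K)=\avg\Omega\big(a+\tfrac12\partial_aU,\,U\big). \]
We call $A(K)=(A_{w_1}(K),\dots,A_{w_d}(K))$ the \emph{action} of $K$.

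\begin{lemma}\label{action}
For $a,a',\alpha\in\real^n$ and $\lambda\in\real^{n+d}$ we have
\begin{equation}\label{daction}
DA_a(K)\Delta=\avg\Omega(\partial_aK,\Delta),\qquad
\avg\Omega(\partial_aK,\partial_{a'}K)=\Omega_0(a,a'),
\end{equation}
and
\begin{equation}\label{flux}
\begin{aligned}
A_a(K+\lambda)&=A_a(K)+\Omega(a,\lambda),\\
A_a(K\circ T_\alpha)&=A_a(K)+\Omega(a,\alpha),\\
A_a(f\circ K)&=A_a(K)+\Omega(a,\omega).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts gives \eqref{daction}. The first two identities of \eqref{flux} follow from the definition, since $K\circ T_\alpha=K_0+\alpha+U\circ T_\alpha$. As $f$ is symplectic, \eqref{daction} shows that $A_a(f\circ K)-A_a(K)$ is constant along the path $K_0+tU$. Its value at $K_0$ is $\Omega(a,\omega)$.
\end{proof}

\subsection{Reducibility of the linearized map}
The computation in this subsection is that of \cite{dgjv05,al12}, adapted to coisotropic tori. Take any $\alpha\in\real^n$ and $\lambda\in\real^{n+d}$, and write $u^+=u\circ T_\alpha$. For $K$ close to $K_0$ in the $C^1$ topology, set
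\begin{equation}\label{error}
E=f\circ K+\lambda-K^+ .
\end{equation}
Let $Y_0$ be the $(n+d)\times d$ matrix whose columns are the unit vectors in the $r$ directions, and put
\[ X=DK,\qquad Y=Y_0\big((XW)^\intercal JY_0\big)^{-1},\qquad M=(X,Y),\qquad L=X^\intercal JX .\]
Then $(XW)^\intercal JY=I$, and $M=I$ when $K=K_0$. Let $L_0$ be the matrix of $\Omega_0$, so that $W^\intercal L_0=0$. Define an $n\times d$ matrix $S$ and a $d\times d$ matrix $B$ by
\[ Df(K)\,Y=X^+S+Y^+B .\]

\begin{lemma}\label{reduce}
We have $\avg L=L_0$ and
\begin{align}
L-L^+&=(DE)^\intercal J\,Df(K)X+(X^+)^\intercal J\,DE,\label{LL}\\
B-I&=-W^\intercal(L-L_0)^+S-(DE\,W)^\intercal J\,Df(K)Y,\label{BI}\\
Df(K)M&=M^+\begin{pmatrix}I&S\\0&I\end{pmatrix}+\big(DE,\ Y^+(B-I)\big).\label{frame}
\end{align}
\end{lemma}

\begin{proof}
The average is given by \eqref{daction}. Differentiating \eqref{error} gives $Df(K)X=X^++DE$, which proves \eqref{frame}. Since $f$ is symplectic, $L=(Df(K)X)^\intercal J\,Df(K)X$, and \eqref{LL} follows. For the same reason
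\[ I=(Df(K)XW)^\intercal J\,Df(K)Y=W^\intercal L^+S+B+(DE\,W)^\intercal J\,Df(K)Y ,\]
which is \eqref{BI}.
\end{proof}

Suppose that $K$ is a KAM torus with frequency $\alpha$. Then $L=L^+$, so $L=L_0$. Hence $K$ is coisotropic, $B=I$, and the last term of \eqref{frame} vanishes. A vector field $M\xi$ along $K$, with $\xi=(\xi_1,\xi_2)\in\real^n\times\real^d$, is invariant under $Df$ if and only if
\[ \xi_2=\xi_2^+,\qquad \xi_1^+-\xi_1=S\xi_2 .\]
The first equation says that $\xi_2$ is constant. The second then has a smooth solution if and only if $(\avg S)\xi_2=0$.

\section{Main results}\label{sec:results}

\begin{defn}
A coisotropic KAM torus \textbf{has twist} if every smooth $Df$-invariant vector field along it is tangent to it.
\end{defn}

By the previous paragraph, this means that $\avg S$ has rank $d$. For Lagrangian tori it is Kolmogorov's non-degeneracy condition.

\begin{theorem}\label{main}
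Let $K_0:\torus^n\to\cM$ be a coisotropic KAM torus of a $C^\infty$ symplectic map, with frequency $\omega$ and codimension $d\ge1$. At least one of the following holds.
\begin{itemize}
\item[(a)] The coisotropic KAM tori with twist that belong to any given $C^\infty$ neighborhood of $K_0$ cover a set of positive Lebesgue measure.
\item[(b)] There is a $C^\infty$ embedding $(\theta,t)\mapsto K_t(\theta)$ of $\torus^n\times(-1,1)$ into $\cM$, extending $K_0$, such that each $K_t$ is a coisotropic KAM torus with frequency $\omega$.
\end{itemize}
In particular, when $d=1$, the KAM tori cover a set of positive measure in every neighborhood of $K_0(\torus^n)$.
\end{theorem}

\begin{proof}[Outline of the proof]
In Section~\ref{sec:family} we find, for each small action $c$ and each frequency in a Cantor set, a torus that is invariant up to a translation. In Section~\ref{sec:gradient} we choose the frequency so that the translation vanishes. It has the form $\omega+W\nabla b(c)$. In Section~\ref{sec:ruling} we show that, unless $\nabla b$ vanishes on a segment, the Hessian of $b$ is invertible with a polynomial bound at points close to $0$. The image of $\nabla b$ then contains balls that are too large to fit in the gaps of the Cantor set. Section~\ref{sec:end} completes the argument.
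\end{proof}

\subsection{Hamiltonian flows}
Consider a Hamiltonian
\begin{equation}\label{ham}
H(\theta,r)=\omega\cdot r+O(|r|^2),\qquad (\theta,r)\in\torus^d\times\real^d,\quad d\ge2,
\end{equation}
and its invariant torus $\cT_0=\{r=0\}$. A KAM torus of $H$ is an invariant Lagrangian torus on which the flow is smoothly conjugate to a Diophantine linear flow.

\begin{cor}\label{flows}
Let $H$ be $C^\infty$ and let $\omega$ be Diophantine.
\begin{itemize}
\item[(i)] Either every neighborhood of $\cT_0$ contains a positive measure set of KAM tori, or $\cT_0$ lies in a $C^\infty$ submanifold of dimension $d+1$ foliated by KAM tori with frequency $\omega$.
\item[(ii)] The torus $\cT_0$ is accumulated by KAM tori within the level $\{H=0\}$.
\end{itemize}
\end{cor}

\subsection{Optimality}
The conclusion of Theorem~\ref{main} cannot be strengthened to give more tori.

\begin{theorem}\label{sharp}
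For every $d\ge2$ and every Diophantine $\omega\in\real^d$, there is a $C^\infty$ symplectic map of $\torus^d\times\{|r|<1\}$ whose $d$-dimensional KAM tori are exactly the tori $\{r=(t,0,\dots,0)\}$, $|t|<1$. They all have frequency $\omega$.
\end{theorem}

The Diophantine condition cannot be weakened either.

\begin{theorem}\label{liouville}
Let $d\ge2$.
\begin{itemize}
\item[(i)] For every Liouville $\omega\in\real^d$, there is a $C^\infty$ Hamiltonian \eqref{ham} on $\torus^d\times\real^d$ such that every non-empty compact invariant set contains $\cT_0$.
\item[(ii)] For a dense set of non-resonant $\omega\in\real^d$, there is a real analytic Hamiltonian with the same property.
\end{itemize}
\end{theorem}

These flows have no invariant torus of dimension at most $d$ other than $\cT_0$, not even a topological one. Indeed, such a torus would contain $\cT_0$, and would equal it by invariance of domain. The last two theorems are proved in Section~\ref{sec:examples}.

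\section{Solution of the modified invariance equation}\label{sec:family}

Fix $\tau'\ge\tau$, to be chosen in Section~\ref{sec:end}, and consider the compact set
\begin{equation}\label{cantor}
\cD=\{p\in\real^d:\ |p|\le1,\ \omega+Wp\in DC(\gamma/2,\tau')\}.
\end{equation}
It contains $0$. We call a function of $(\theta,c,p)$ \emph{regular} if all its partial derivatives of order at most $5$ in $p$, and of any order in $(\theta,c)$, exist and are continuous. We call it \emph{negligible} if, moreover, these derivatives vanish for $p\in\cD$.

\begin{proposition}\label{family}
There are regular maps $K(\theta,c,p)\in\cM$ and $\ell(c,p)\in\real^d$, defined for $c\in\real^d$ near $0$ and $p\in\real^d$, such that
\[ K(\cdot,0,p)=K_0,\qquad \ell(0,p)=0,\qquad A(K(\cdot,c,p))=c, \]
and such that
\begin{equation}\label{modified}
f\circ K+W(p+\ell)-K\circ T_{\omega+Wp}
\end{equation}
is negligible.
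\end{proposition}

We use the implicit function theorem with quadratic error, which goes back to Zehnder \cite{ze75}, in Hamilton's formulation.

\begin{theorem}[{\cite[Part III, Theorem 3.3.1]{ha82}}]\label{hamilton}
Let $\cF(u,c)$ be a smooth tame map from an open subset of a product of two tame Fr\'echet spaces to a third one, with $\cF(0,0)=0$. Suppose that there are smooth tame maps $V(u,c)h$, linear in $h$, and $Q(u,c)\{h_1,h_2\}$, bilinear in $(h_1,h_2)$, such that
\[ D_u\cF(u,c)\,V(u,c)h=h+Q(u,c)\{\cF(u,c),h\} .\]
Then there is a smooth map $c\mapsto u(c)$, defined near $0$, with $u(0)=0$ and $\cF(u(c),c)=0$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{family}]
We treat all $p\in\cD$ at once, by working with coefficients in an algebra of functions of $p$.

\emph{Step 1: the spaces.} Let $C^5_b(\real^d)$ be the Banach algebra of functions with bounded continuous derivatives up to order $5$. Let $\cA$ be its quotient by the closed ideal of functions whose $5$-jet vanishes on $\cD$. By Whitney's extension theorem \cite{wh34,ma66}, the quotient map has a bounded linear right inverse. Let $\cX$ be the space of real Fourier series $u=\sum u_ke^{2\pi ik\cdot\theta}$, with $u_k\in\cA\otimes\complex$, for which all the norms
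\[ \|u\|_s=\sum_k(1+|k|)^s\|u_k\|_{\cA} \]
are finite. Grouping the modes in shells $e^j\le1+|k|<e^{j+1}$ shows that $\cX$ is a tame Fr\'echet space. Its norms are equivalent, up to a fixed loss of derivatives, to those of $C^s(\torus^n,\cA)$. Derivatives in $\theta$, products and composition with a smooth function are smooth tame maps. For composition, extend $u$ to all $p$, and apply the chain rule and the interpolation inequalities in $\theta$ to the resulting $C^5_b(\real^d)$-valued function.

Take $\alpha=\omega+Wp$. The shift $u\mapsto u^+$ multiplies $u_k$ by $e^{2\pi ik\cdot\alpha}$, whose norm in $\cA$ is $O(1+|k|^5)$, so it is tame. For $k\ne0$, the function $z_k=1-e^{2\pi ik\cdot\alpha}$ satisfies $|z_k|\ge2\gamma|k|^{-\tau'}$ on $\cD$. Let $\psi$ be a smooth function on $\complex$ that vanishes near $0$ and equals $1$ outside the unit disc. Then $\psi(|k|^{\tau'}z_k/\gamma)/z_k$ represents the inverse of $z_k$ in $\cA\otimes\complex$, and its norm grows at most polynomially in $k$. We obtain a tame linear operator $\cR$ on $\cX$ such that
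\[ \cR u-(\cR u)^+=\cR(u-u^+)=u-\avg u,\qquad \avg\cR u=0 .\]

\emph{Step 2: the approximate inverse.} The unknowns are $U\in\cX^{n+d}$ and $m\in\cA^{n+d}$. With $K=K_0+U$, $\lambda=Wp+m$ and $E$ as in \eqref{error}, put
\[ \cF(U,m;c)=\big(E,\ A(K)-c\big)\in\cX^{n+d}\times\cA^d .\]
This map is smooth and tame near the origin, where it vanishes. Its derivative in $(U,m)$ is
\[ (\Delta,\mu)\longmapsto\Big(Df(K)\Delta-\Delta^++\mu,\ \avg\big((XW)^\intercal J\Delta\big)\Big).\]

The identities of Lemma~\ref{reduce} hold for every $\alpha$, hence for $5$-jets in $p$. Write $L-L_0=\cR(L-L^+)$ and substitute \eqref{LL} into \eqref{BI}. This expresses the last term of \eqref{frame} as $\cB(U)E$, where $\cB$ is a smooth tame map that is linear in its last argument.

Given $(h,h')\in\cX^{n+d}\times\cA^d$, and constants $\mu\in\cA^{n+d}$, $\nu\in\cA^d$ still to be chosen, define
\[ \eta=(M^+)^{-1}(h-\mu),\quad \xi_2=\cR\eta_2+\nu,\quad \xi_1=\cR(\eta_1-S\xi_2),\quad \Delta=M\xi .\]
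The subscripts $1$ and $2$ denote the first $n$ and the last $d$ components. We require
\begin{equation}\label{averages}
\avg\eta_2=0,\qquad \avg\big((XW)^\intercal J\Delta\big)=h',\qquad \avg(\eta_1-S\xi_2)=0 .
\end{equation}
This is a square linear system for $(\mu,\nu)$ over the Banach algebra $\cA$. At $U=0$ it is triangular, with solution
\[ \mu_2=\avg h_2,\qquad \nu=h',\qquad \mu_1=\avg(h_1-S\xi_2). \]
Its matrix is therefore invertible for $U$ near $0$, and $(\Delta,\mu)$ is a smooth tame function of $(U,h,h')$, linear in $(h,h')$. By \eqref{frame} and \eqref{averages},
\[ Df(K)\Delta-\Delta^++\mu=M^+\eta+\mu+(\cB(U)E)\xi=h+(\cB(U)E)\xi .\]
So Theorem~\ref{hamilton} applies. It gives a smooth solution $c\mapsto(U,m)$ of $\cF=0$ that vanishes at $c=0$.

\emph{Step 3: extension.} The linear extension operator turns $U$ and $m$ into regular functions that vanish at $c=0$, and for which $E$ and $A(K)-c$ are negligible. We add to $U$ the negligible term $(0,c-A(K))$, which does not depend on $\theta$. By \eqref{flux}, we now have $A(K)=c$ for all $p$, and $E$ is still negligible.

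Since $f\circ K+Wp+m=K^++E$, the identities \eqref{flux} also give
\[ \Omega(a,m)=A_a(K^++E)-A_a(K^+)\qquad\forall a\in\real^n .\]
The right-hand side is negligible. As the $\Omega$-orthogonal of $\real^n$ is $W\real^d$, it follows that $m-W\ell$ is negligible, where $W\ell$ is the Euclidean projection of $m$ on $W\real^d$. Hence \eqref{modified} is negligible.
\end{proof}

\section{The frequency as a gradient}\label{sec:gradient}

\begin{proposition}\label{gradient}
There are a $C^5$ function $b$ on a ball around $0\in\real^d$, with $\nabla b(0)=0$, and a $C^5$ diffeomorphism $\Phi$ from the product of $\torus^n$ and this ball onto a neighborhood of $K_0(\torus^n)$, with the following property. Whenever $p=\nabla b(c)$ belongs to $\cD$, we have $\Phi(\cdot,c)=K(\cdot,c,p)$, this embedding is a coisotropic KAM torus with frequency $\omega+Wp$, and
\[ \avg S=W\,D^2b(c). \]
\end{proposition}

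\begin{proof}
Since $\ell(0,p)=0$, the equation $p+\ell(c,p)=0$ has a $C^5$ solution $p=P(c)$ with $P(0)=0$. Put
\begin{gather*}
\Phi(\theta,c)=K(\theta,c,P(c)),\qquad \Psi(\theta,c)=\Phi(\theta+\omega+WP(c),c),\\
e=f\circ\Phi-\Psi,\qquad \delta(c)=\dist(P(c),\cD).
\end{gather*}
The error $e$ is the negligible function \eqref{modified} evaluated at $p=P(c)$. By Taylor's formula,
\begin{equation}\label{small}
|e|+|\partial_ce|\le C\delta(c)^2 .
\end{equation}

Write $\partial_i=\partial/\partial c_i$. Since $A(\Phi(\cdot,c))=c$, the identities \eqref{daction} give
\begin{equation}\label{dual}
\avg\Omega(\partial_{w_k}\Phi,\partial_j\Phi)=\delta_{kj},\qquad \avg\Omega(\partial_{w_k}\Phi,\partial_{w_l}\Phi)=0 .
\end{equation}
Up to a translation in $\theta$, the vector $\partial_i\Psi$ equals $\partial_i\Phi+\sum_k\partial_iP_k\,\partial_{w_k}\Phi$. Hence
\[ \avg\Omega(\partial_i\Psi,\partial_j\Psi)=\avg\Omega(\partial_i\Phi,\partial_j\Phi)+\partial_iP_j-\partial_jP_i .\]
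Next, define the $C^4$ functions $\zeta_j=\avg\Omega(e,\partial_j\Psi+\frac12\partial_je)$. Direct differentiation gives
\[ \avg\Omega\big(\partial_i(\Psi+e),\partial_j(\Psi+e)\big)=\avg\Omega(\partial_i\Psi,\partial_j\Psi)+\partial_i\zeta_j-\partial_j\zeta_i .\]
The left-hand side equals $\avg\Omega(\partial_i\Phi,\partial_j\Phi)$, because $\Psi+e=f\circ\Phi$. Combining the last two formulas, we find that the $1$-form $(P+\zeta)\cdot dc$ is closed. So
\[ \nabla b=P+\zeta \]
for a function $b$ of class $C^5$, and $\nabla b(0)=0$.

Suppose that $\nabla b(c)\in\cD$. Then $\delta(c)\le|\zeta(c)|\le C\delta(c)^2$. Since $\delta(c)\le|P(c)|$ is small, this forces $\delta(c)=0$. By \eqref{small}, the functions $e$, $\partial_ce$, $\zeta$ and $D\zeta$ vanish at $c$. Thus $P(c)=\nabla b(c)$, $DP(c)=D^2b(c)$, and $\Phi(\cdot,c)$ is a KAM torus with the stated frequency. It is coisotropic by Section~\ref{sec:prelim}.

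At such a point write $\partial_c\Phi=M\xi$, where $\xi$ is an $(n+d)\times d$ matrix. By \eqref{frame}, the equation $\partial_ce=0$ becomes
\[ \xi_2=\xi_2^+,\qquad \xi_1+S\xi_2-\xi_1^+=W\,D^2b(c) .\]
So $\xi_2$ is constant. Since $(XW)^\intercal JM=(0,I)$, the first identity of \eqref{dual} gives $\xi_2=I$. Averaging the second equation gives $\avg S=W\,D^2b(c)$. Finally, $\xi_2=I$ shows that $D\Phi$ is invertible along the torus. This applies at $c=0$, so $\Phi$ is a diffeomorphism onto its image once the ball is made small enough.
\end{proof}

\section{Gradient maps with almost degenerate Hessian}\label{sec:ruling}

This section is independent of the previous ones. For a function $b$ on an open subset of $\real^d$, let $s_1(x)\ge\dots\ge s_d(x)$ be the singular values of $D^2b(x)$. Put
\[ N_j=(4d+72)^{j-1} .\]

\begin{proposition}\label{ruling}
Let $b$ be of class $C^5$ near $0\in\real^d$, with $\nabla b(0)=0$. If $s_d\le|\nabla b|^{N_d}$ in a neighborhood of $0$, then $\nabla b$ vanishes on a segment of positive length with midpoint $0$.
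\end{proposition}

\begin{proof}
Let $j\ge0$ be the smallest integer such that
\begin{equation}\label{upper}
s_{j+1}\le|\nabla b|^{N_{j+1}}
\end{equation}
holds near $0$. By hypothesis $j<d$. Fix $0<\rho\le1/2$ such that $b$ is $C^5$ and satisfies \eqref{upper} on $\{|x|\le2\rho\}$. If $j=0$, then $|D^2b|\le|\nabla b|$, and Gronwall's inequality along rays gives $\nabla b=0$ on this ball.

Suppose that $j\ge1$. By minimality, there are points $x_0$ arbitrarily close to $0$ with $s_j(x_0)>|\nabla b(x_0)|^{N_j}$. Take $\eps=|\nabla b(x_0)|$ if this is not zero, and a sufficiently small $\eps>0$ otherwise. We obtain pairs $(x_0,\eps)$, as small as we wish, with
\[ |\nabla b(x_0)|\le\eps,\qquad s_j(x_0)\ge\eps^{N_j}. \]
Fix one of them, and set
\[ q=\eps^{-N_j},\qquad Q=q^4\ge\eps^{-4} .\]
The constants $C$ below, and those implied by $O(\cdot)$, do not depend on $(x_0,\eps)$. Diagonalizing $D^2b(x_0)$, we find orthonormal coordinates $x=(y,z)\in\real^j\times\real^{d-j}$ in which $|b_{yy}(x_0)^{-1}|\le q$.

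\emph{Step 1: a partial Legendre transform.} Let $F(x)=(b_y(x),z)$. Suppose that $|\bar x|\le\rho$ and $|b_{yy}(\bar x)^{-1}|\le R$, with $R\ge1$. Then $|DF(\bar x)^{-1}|\le CR$. By the inverse function theorem, $F$ has a local inverse $(p,z)\mapsto(y(p,z),z)$ on the ball of radius $1/(CR^2)$ around $F(\bar x)$. It takes its values within $\min(\rho,1/R)$ of $\bar x$, where $|b_{yy}^{-1}|\le2R$. Its derivatives of order $k=1,\dots,4$ are bounded by $CR^{2k-1}$. On this ball the function $g(p,z)=b(y,z)-p\cdot y$ satisfies
\begin{equation}\label{legendre}
g_p=-y,\qquad g_z=b_z,\qquad g_{pp}=-b_{yy}^{-1},\qquad g_{zz}=b_{zz}-b_{zy}b_{yy}^{-1}b_{yz}.
\end{equation}
The first two identities show that $g$ is $C^5$ and that
\begin{equation}\label{gbounds}
|D^kg|\le CR^{2k-3}\qquad(2\le k\le5).
\end{equation}

\emph{Step 2: $g$ is almost affine in $z$.} Suppose that $\bar x$ satisfies
\begin{equation}\label{region}
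|\bar x|\le\rho,\qquad |\nabla b(\bar x)|\le2\eps,\qquad |b_{yy}(\bar x)^{-1}|\le Q ,
\end{equation}
and apply Step 1 with $R=Q$. On the image of the local inverse, $|\nabla b|\le2\eps+C/Q\le3\eps$. So \eqref{upper} gives
\[ s_{j+1}\le(3\eps)^{N_{j+1}}=CQ^{-d-18} \]
there. Each entry of the Schur complement $g_{zz}$ is a minor of order $j+1$ of $D^2b$, divided by $\det b_{yy}$. Such a minor is at most $s_1\cdots s_{j+1}\le Cs_{j+1}$ in absolute value, while $|\det b_{yy}|\ge(2Q)^{-j}$. Therefore $|g_{zz}|\le CQ^{-18}$ on the whole ball.

By \eqref{gbounds}, the third derivatives of $g_{zz}$ are bounded by $CQ^7$. Hence the quadratic Taylor polynomial of $g_{zz}$ at $F(\bar x)$ is bounded by
\[ CQ^{-18}+CQ^7Q^{-24}\le CQ^{-17} \]
on the ball of radius $Q^{-8}$. Its coefficients of degree $k$ are then $O(Q^{8k-17})$. We conclude that
\begin{equation}\label{affine}
|D^kg_{zz}(F(\bar x))|\le C/Q\qquad(k=0,1,2).
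\end{equation}

\emph{Step 3: continuation.} Fix a unit vector $v\in\real^{d-j}$, and let $x(t)$ solve
\[ \dot x=DF(x)^{-1}(0,v),\qquad x(0)=x_0 .\]
Thus $F(x(t))=F(x_0)+t(0,v)$. The inequalities \eqref{region} define a compact set on which $DF$ is invertible, and they are strict at $x_0$. Since $z$ moves with unit speed, there are first times $t_-<0<t_+$ at which one of them becomes an equality, and $|t_\pm|\le2\rho\le1$.

On $[t_-,t_+]$, the identities \eqref{legendre} and the estimate \eqref{affine} give
\[ \frac{d}{dt}\nabla b(x(t))=O(1/Q),\qquad \ddot x(t)=O(1/Q),\qquad \frac{d^2}{dt^2}\,b_{yy}(x(t))^{-1}=O(1/Q). \]
Moreover, \eqref{gbounds} with $R=q$ shows that the first derivative of $b_{yy}(x(t))^{-1}$ at $t=0$ is $O(q^3)$. For small $\eps$, it follows that on the whole interval
\[ |\nabla b(x(t))|\le\eps+C/Q<2\eps,\qquad |b_{yy}(x(t))^{-1}|\le q+Cq^3+C/Q<Q .\]
So the inequality that becomes an equality is the first one: $|x(t_\pm)|=\rho$.

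We also have $x(t)=x_0+t\dot x(0)+O(1/Q)$. Consequently $|\nabla b|\le2\eps+C/Q$ on the segment of length $\rho$ with midpoint $x_0$ and direction $\dot x(0)$. Now let $(x_0,\eps)\to0$ along a sequence for which these directions converge. The limit segment has midpoint $0$ and length $\rho$, and $\nabla b$ vanishes on it.
\end{proof}

\section{Proof of the main theorem}\label{sec:end}

Put $N=N_d$. This exponent depends only on $d$, so we may choose
\[ \tau'=n+(\tau+1)(2dN+2) \]
in the definition \eqref{cantor} of $\cD$, before constructing $b$.

\begin{lemma}\label{gaps}
For $0<\eps\le1$, we have $\Leb\big(\{|p|\le\eps\}\setminus\cD\big)\le C\eps^{2dN+1}$.
\end{lemma}

\begin{proof}
A point $p$ of this set lies in a slab
\[ |k\cdot\omega-l+(W^\intercal k)\cdot p|<\tfrac\gamma2|k|^{-\tau'} \]
with $k\ne0$. By \eqref{dioph}, this requires $\eps|W^\intercal k|\ge\frac\gamma2|k|^{-\tau}$. Hence $|k|\ge k_*:=C^{-1}\eps^{-1/(\tau+1)}$, and the width of the slab is at most $2|k|^{\tau-\tau'}$. For each $k$, only $O(|k|)$ values of $l$ occur. The total measure is at most
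\[ C\sum_{|k|\ge k_*}|k|^{\tau+1-\tau'}\le Ck_*^{\,n+\tau+1-\tau'}\le C\eps^{2dN+1}. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $b$ and $\Phi$ be given by Proposition~\ref{gradient}.

Suppose first that $s_d\le|\nabla b|^N$ near $0$. By Proposition~\ref{ruling}, there is a small vector $v\neq0$ such that $\nabla b(tv)=0$ for $|t|<1$. Since $0\in\cD$, each
\[ K_t=\Phi(\cdot,tv)=K(\cdot,tv,0) \]
is a coisotropic KAM torus with frequency $\omega$. The first expression shows that $(\theta,t)\mapsto K_t(\theta)$ is an embedding, and the second that it is $C^\infty$. This is (b).

Otherwise, as in the proof of Proposition~\ref{ruling}, there are arbitrarily small pairs $(c_0,\eps)$ with $|\nabla b(c_0)|\le\eps$ and $s_d(c_0)\ge\eps^N$. By the inverse function theorem, $\nabla b$ maps a neighborhood of $c_0$ of diameter $O(\eps^N)$ diffeomorphically onto the ball of radius $\eps^{2N}/C$ around $\nabla b(c_0)$. This ball lies in $\{|p|\le2\eps\}$ and has volume at least $\eps^{2dN}/C$. By Lemma~\ref{gaps}, it meets $\cD$ in a set of positive measure when $\eps$ is small.

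We thus find, arbitrarily close to $0$, a positive measure set of points $c$ at which $\nabla b(c)\in\cD$ and $D^2b(c)$ is invertible. The corresponding tori $\Phi(\cdot,c)$ are coisotropic KAM tori with twist. They tend to $K_0$ in $C^\infty$ as $c\to0$, and their union has positive measure because $\Phi$ is a diffeomorphism. This is (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{flows}]
(i) For almost every $t\in[1,2]$, the vector $t\omega$ satisfies \eqref{dioph} with some constants; this follows by summing the lengths of the excluded intervals, as in Lemma~\ref{gaps}. Fix such a $t$ and apply Theorem~\ref{main} to the time-$t$ map. Let $K$ be one of the resulting tori, and $\alpha$ its frequency. The function $H\circ K$ is invariant under $T_\alpha$, so it is constant. As $K$ is Lagrangian, the Hamiltonian vector field along $K$ has the form $DK\,v$. The function $v$ is also invariant under $T_\alpha$, so it is constant. Since $tv\equiv\alpha$ modulo $\zed^d$, the vector $v$ is Diophantine. In case (b), it equals $\omega$ by continuity.

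(ii) The return map to $\{H=0,\ \theta_d=0\}$ is symplectic, and $\cT_0$ cuts this section along a Lagrangian KAM torus. Apply Theorem~\ref{main} to it. Each resulting torus generates an invariant Lagrangian torus in $\{H=0\}$, on which the flow is a special flow over a Diophantine translation. The return time is smooth, hence smoothly cohomologous to a constant. So this flow is smoothly conjugate to a Diophantine linear flow.
\end{proof}

\section{Construction of the examples}\label{sec:examples}

\subsection{A single family of tori}
As in \cite{efk15}, we let the frequency approach $\omega$ along a chain of resonant hyperplanes. Here their normals are chosen almost parallel, which confines the KAM tori to a line.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $e_1,e_2$ be the first two coordinate vectors, and let $\rho_i=4^{-i}$ for $i\ge1$. Choose $p_i\in\mathbb Q^d$ so close to $\omega+2^{-i^2}e_2$ that $|p_i-\omega|\le2^{1-i^2}$, and that $p_i-p_{i+1}$ makes an angle less than $\rho_i/10$ with $e_2$. Let $k_i$ be the orthogonal projection of $e_1$ on $(p_i-p_{i+1})^\perp$. It is a rational vector that makes an angle less than $\rho_i/10$ with $e_1$.

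Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. On $\{|r|<1\}$, define
\[ \chi_i(r)=\chi\big(\dist(r,\real k_i)/\rho_i\big),\qquad
\beta(r)=\omega\cdot r+\sum_{i\ge1}\chi_i(r)\,(p_i-p_{i+1})\cdot r .\]
The series converges in every $C^s$ norm. The function $\chi_i$ vanishes where $\dist(r,\real e_1)\le0.9\rho_i$, and equals $1$ where $\dist(r,\real e_1)\ge2.1\rho_i$. In particular, $\nabla\beta=\omega$ on $\real e_1$. The transition regions are disjoint, so near any point outside $\real e_1$ there is an $i$ with
\[ \beta(r)=p_{i+1}\cdot r+\chi_i(r)\,(p_i-p_{i+1})\cdot r .\]
The last term is constant in the direction of $k_i$. Hence $k_i\cdot\nabla\beta=k_i\cdot p_{i+1}$ is rational, and the translation by $\nabla\beta(r)$ is not minimal.

Take $f(\theta,r)=(\theta+\nabla\beta(r),r)$. A $d$-dimensional KAM torus has a dense orbit, so it is a level set of $r$, on which $f$ is minimal. The theorem follows.
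\end{proof}

\subsection{Isolated Liouville tori}
We use approximation by conjugation \cite{ak70}, in the Baire category form of \cite{fh77}; see \cite{efk15,fs17,ff19} for related Hamiltonian constructions. For $R>1$, let
\[ C_R=\torus^d\times\{1/R\le|r|\le R\}. \]

\begin{lemma}\label{stretch}
Let $\chi$ be a smooth function on $\real^d$, bounded together with its derivatives, such that $\chi>R$ on $\{1/R\le|r|\le R\}$. Let $k\in\zed^d\setminus\{0\}$, and let $\phi$ be the time-one map of the Hamiltonian
\[ G=\frac{\chi(r)\sin(2\pi k\cdot\theta)}{2\pi|k|}. \]
Then none of the tori $\phi^{-1}(\{r=c\})$, $c\in\real^d$, is contained in $C_R$.
\end{lemma}

\begin{proof}
With $v=k/|k|$ and $\varphi=2\pi k\cdot\theta$, the flow of $G$ satisfies
\begin{equation}\label{reduced}
\dot\varphi=v\cdot\nabla\chi(r)\,\sin\varphi,\qquad \dot r=-\chi(r)\cos\varphi\ v .
\end{equation}
So the projection of $\phi^{-1}(\{r=c\})$ to the $r$ variable is a connected subset of the line $c+\real v$. Taking $\varphi=0$ and $\varphi=\pi$, we see that it contains the images of $c$ under the time $\pm1$ maps of the vector field $\chi v$. It therefore contains the piece of trajectory that joins them. If the torus were contained in $C_R$, this would be a segment of length greater than $2R$ inside a ball of radius $R$.
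\end{proof}

\begin{proof}[Proof of Theorem~\ref{liouville}(i)]
Let $H_0=\omega\cdot r$. Consider the functions $H_0\circ\Phi$, where $\Phi$ is a symplectic diffeomorphism of $\torus^d\times\real^d$ equal to the identity near $\cT_0$. Let $\mathcal H$ be their closure for $C^\infty$ convergence on compact sets. It is a Baire space, and its elements have the form \eqref{ham}. Let $\cO_j$ be the set of those $H\in\mathcal H$ that have no complete orbit in $C_j$. Since $C_j$ is compact, $\cO_j$ is open.

To see that $\cO_j$ is dense, take $H_0\circ\Phi$, and choose $R$ with $\Phi(C_j)\subset C_R$. Fix $\chi$ as in Lemma~\ref{stretch}, with compact support in $\{r\neq0\}$. Each orbit of $H_0\circ\phi\circ\Phi$ is dense in a torus $\Phi^{-1}\phi^{-1}(\{r=c\})$. By the lemma, $H_0\circ\phi\circ\Phi\in\cO_j$ for every $k$.

By \eqref{reduced}, the map $\phi$ changes $r$ by $s(\varphi,r,v)\,v$, where $s$ is a smooth function with compact support that is independent of $k$. Hence
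\[ \|H_0\circ\phi-H_0\|_{C^m}\le C(m,\chi)\,|k\cdot\omega|\,|k|^m .\]
Since $\omega$ is Liouville, there is a sequence of vectors $k$ along which this tends to $0$ for every $m$. So $\cO_j$ is dense.

Take $H\in\bigcap_{j\ge2}\cO_j$. A non-empty compact invariant set of $H$ lies in no $C_j$, so it meets $\cT_0$. It then contains $\cT_0$, on which the flow is minimal.
\end{proof}

In the analytic case we replace $\phi$ by a product of entire shears, and let the frequency and the torus move slightly at each step. Approximation by entire shears was brought into the conjugation method by Berger \cite{be24}.

\begin{proof}[Proof of Theorem~\ref{liouville}(ii)]
For $k\in\zed^d$ and $\xi\in\real^d$, put $\psi=2\pi k\cdot\theta+\xi\cdot r$. The flow of the Hamiltonian $\sin\psi$ is
\[ (\theta,r)\longmapsto(\theta+t\xi\cos\psi,\ r-2\pi tk\cos\psi). \]
For real $t$, these maps generate a group $\mathcal G$ of real, entire, symplectic automorphisms of $(\complex^d/\zed^d)\times\complex^d$. To $\omega\in\real^d$ and $\Phi\in\mathcal G$ we associate the triple
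\[ (\omega,H,K)=\big(\omega,\ (\omega\cdot r)\circ\Phi,\ \Phi^{-1}(\cdot,0)\big). \]
Let $\mathcal H$ now be the closure of the set of these triples, for uniform convergence of $H$ and $K$ on complex compact sets. It is a Baire space. For each of its elements, $K^*\Omega=0$, $H\circ K=0$, and the Hamiltonian vector field along $K$ is $DK\,\omega$.

Let $C_j(K)$ be the set of real points with $|r|\le j$ whose distance to $K(\torus^d)$ is at least $1/j$. Let $\cO_j$ be the set of triples such that $H$ has no complete orbit in $C_j(K)$, and $k\cdot\omega\ne0$ for $0<|k|\le j$. By compactness, $\cO_j$ is open.

To prove that it is dense, it suffices to approximate a triple associated to $(\omega,\Phi)$ with $k\cdot\omega=0$ for some $k\neq0$, since such triples are dense. Choose $R$ with $\Phi(C_{2j}(K))\subset C_R$. Apply Lemma~\ref{stretch} with this $k$ and with
\[ \chi(r)=\Lambda\sum_{i=1}^d\big(1-\cos(r_i/R)\big), \]
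where $\Lambda$ is large. Then $G$ is a finite linear combination of functions $\sin(2\pi k\cdot\theta+\xi\cdot r)$, all with the same $k$. Let $\phi_m\in\mathcal G$ be the $m$-th iterate of the composition of the time-$1/m$ maps of its terms. Each $\phi_m$ moves $r$ parallel to $k$, so it preserves $\omega\cdot r$.

By the Lie--Trotter formula, $\phi_m^{\pm1}\to\phi^{\pm1}$ uniformly on every compact set of points whose orbits under $G$ exist for $-1\le t\le1$. This includes all real points. It also includes the complex manifold $\{r=0\}$, which consists of equilibria of $G$. Two things follow for large $m$. First, no torus $\phi_m^{-1}(\{r=c\})$ lies in $C_R$, since otherwise a limit of such tori would contradict the lemma. Second, $K_m=\Phi^{-1}\circ\phi_m^{-1}(\cdot,0)$ is as close to $K$ as we wish, and so $C_j(K_m)\subset C_{2j}(K)$.

The triple associated to $(\omega,\phi_m\circ\Phi)$ is $(\omega,H,K_m)$. Fix a large $m$, and then replace $\omega$ by a very close non-resonant vector. The new triple is still close to $(\omega,H,K)$. Each of its real orbits is dense in a torus $\Phi^{-1}\phi_m^{-1}(\{r=c\})$, so it belongs to $\cO_j$.

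Given $\omega_0\in\real^d$, choose $(\omega,H,K)\in\bigcap_j\cO_j$ close to the triple associated to $(\omega_0,\mathrm{Id})$. Then $\omega$ is non-resonant and close to $\omega_0$, and every non-empty compact invariant set contains $K(\torus^d)$. Write $K=(K_\theta,K_r)$. The map $K_\theta$ is a diffeomorphism of $\torus^d$, and $K$ is Lagrangian. Hence
\[ (\theta,r)\longmapsto\big(K_\theta(\theta),\ K_r(\theta)+(DK_\theta(\theta)^\intercal)^{-1}r\big) \]
is a real analytic symplectic diffeomorphism of $\torus^d\times\real^d$. It brings $H$ to the form \eqref{ham}.
\end{proof}

\section{Comparison with the presymplectic case}

Theorem~\ref{main} allows the torus to carry a non-zero presymplectic form, but it needs the ambient form to be non-degenerate. Consider the setting of \cite{al12}: the manifold $T^*\torus^d\times\torus^m$, with coordinates $(x,y,z)$ and the form $dx\wedge dy$. Assume $m\ge2$, and let $(\omega',\omega'')\in\real^d\times\real^m$ be Diophantine.

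There is a smooth curve $\Gamma:[0,\infty)\to\real^m$, with $\Gamma(0)=\omega''$, such that for each $t>0$ one of the first two coordinates of $\Gamma(t)$ is rational. It suffices to follow, in these two coordinates, a staircase whose rational corners converge fast enough, and to pause at each corner. The map
\[ f(x,y,z)=\big(x+\omega',\ y,\ z+\Gamma(|y|^2)\big) \]
is presymplectic, and $\{y=0\}$ is its only KAM torus of dimension $d+m$.

The difference lies in Proposition~\ref{gradient}. The frequencies along the kernel of the ambient form have no conjugate actions, so they are not components of a gradient, and Proposition~\ref{ruling} does not constrain them. These are the frequencies for which external parameters remain in \cite{al12}, even under exactness and twist.

\end{document}
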